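\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}\newcommand{\kk}{\mathfrak k}\newcommand{\p}{\mathfrak p}
\newcommand{\U}{\mathfrak U}\newcommand{\B}{\mathcal B}\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}\newcommand{\FF}{\mathcal F}
\newcommand{\bsl}{\backslash}\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm{fin}}
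\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pr}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Conv}{Conv}\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Subconvex bounds for arbitrary $K$-types]{Subconvex bounds for Hecke--Maass forms of arbitrary $K$-type on all compact congruence quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a connected semisimple group which is anisotropic over $\Q$, let $G=H(\R)$ be non-compact, and let $K\subset G$ be a maximal compact subgroup. We prove subconvex sup-norm bounds for Hecke--Maass forms on the congruence quotients of $G$, uniformly in the $K$-type and with no further condition on $H$. The dependence on the $K$-type and on the rank is the one predicted by Ramacher and Wakatsuki. If $G$ has no compact factors, we show that every Hecke eigenfunction of an invariant elliptic operator beats its own best local bound by a power of the eigenvalue. Both results rest on a polynomial bound for the mass of an arbitrary Hecke eigenfunction near a proper subvariety of $G$.
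\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $P$ be a positive elliptic operator of order $m$ on a closed manifold of dimension $d$. By H\"ormander's work on the spectral function \cite{Ho68}, an $L^2$-normalized eigenfunction with eigenvalue $\lambda\ge1$ obeys the \emph{convex bound} $\norm\phi_\infty\ll\lambda^{(d-1)/2m}$. Joint eigenfunctions of several operators do better. On a compact locally symmetric space $\Gamma\bsl G/K$ of dimension $n$ and rank $r$, Sarnak \cite{Sa} obtained
\begin{equation}\label{eq:sarnak}
\norm\phi_\infty\ll\lambda^{\frac{n-r}4}
\end{equation}
for eigenfunctions of all invariant differential operators, $\lambda$ being the Laplace eigenvalue. Geometric arguments can save powers of $\log\lambda$ here \cite{Lut}. For Hecke eigenfunctions on congruence quotients one asks for a \emph{subconvex bound}, which saves a power of $\lambda$. The first one is due to Iwaniec and Sarnak \cite{IS}. After work of Blomer--Pohl \cite{BP} and Blomer--Maga \cite{BM}, Marshall \cite{Ma} proved such bounds under a condition (WS). It requires the group to be quasi-split at a real place, and not isogenous there to a product of odd special unitary groups.

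Ramacher and Wakatsuki \cite{RW} took the problem from $\Gamma\bsl G/K$ to the compact quotient $\Gamma\bsl G$. Let $P$ be a left-invariant elliptic operator of order $m$ commuting with $K$, and let $\phi$ be a normalized joint eigenfunction of $P$ and of Hecke operators, of $K$-type $\sigma$. Their main theorem for semisimple groups \cite[Theorem 7.4]{RW} gives
\begin{equation}\label{eq:RW}
\norm\phi_\infty\ll\Big(d_\sigma\sup_{u\le\lfloor\frac{\dim K}2+1\rfloor}\norm{D^u\sigma}_\infty\Big)^{1/2}\lambda^{\frac{n-1}{2m}-\delta},
\end{equation}
where $d_\sigma$ is the dimension of $\sigma$ and the $D^u\sigma$ are derivatives of its character. It assumes (WS), strict convexity of the cospheres of $P$, and class number one. They predicted that the first factor can be lowered to $d_\sigma$, and that $n-1$ can be lowered to $n-r$ for eigenfunctions of the center $\mathcal Z$ of the enveloping algebra $\U$. Later, Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM1,BHMM2} obtained power savings for \emph{minimal} $K$-types, on compact parts of non-compact quotients of $\mathrm{SL}(2,\C)$ and $\mathrm{GL}(n,\R)$.

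\medskip

Our first main result proves both predictions and removes all three hypotheses. Let $H$ be any connected semisimple group which is anisotropic over $\Q$, with $G=H(\R)$ non-compact. Write $d(\phi)$ for the dimension of the span of the $K$-translates of $\phi$. We show in Theorem \ref{thm:equiv} that
\begin{equation}\label{eq:main1}
\norm\phi_\infty\ll d(\phi)^{1/2}\,\lambda^{\frac{n-1}{2m}-\delta},
\end{equation}
and that eigenfunctions of $\mathcal Z$ satisfy
\begin{equation}\label{eq:main2}
\norm\phi_\infty\ll d(\phi)^{1/2}\,\lambda^{\frac{n-r}{2m}-\delta}.
\end{equation}
Neither $\delta>0$ nor the implied constants depend on $\sigma$, and $\sigma$ need not be minimal. One always has $d(\phi)^{1/2}\le d_\sigma$. If $\phi$ generates an irreducible $K$-module, then $d(\phi)^{1/2}=\sqrt{d_\sigma}$, which is smaller than the predicted factor.

For singular parameters or special $K$-types, the convex bound behind \eqref{eq:main2} is not the best local estimate. Our second main result beats the best one, whatever it is. In Definition \ref{def:B} we attach to $\phi$ the optimal constant $\B(\phi)$ in the local Sobolev inequality for the left translates of $\phi$. Up to a constant, it is at least as small as any bound coming from a pre-trace inequality with a test function of bounded support. If $G$ has no compact factors, Theorem \ref{thm:nonequiv} and Proposition \ref{prop:convex} give
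\begin{equation}\label{eq:main3}
\norm\phi_\infty\ll\lambda^{-\delta}\,\B(\phi),\qquad \B(\phi)^2\ll\dim\big(\U_{C\lambda^{1/m}}\,\phi\big),
\end{equation}
where $\U_k$ consists of the elements of order at most $k$. This holds for \emph{every} invariant elliptic operator and every Hecke eigenfunction of it, with no condition involving $K$. The first inequality fails for compact $G$, see Remark \ref{rem:sharp}.

\medskip

We now describe the method. The arithmetic input is Theorem \ref{thm:nonconc}. It says that
\begin{equation}\label{eq:main4}
\int_{\{g\in B\,:\,|Q(g)|\le\eps\norm Q\}}|\phi(xg)|^2\,dg\ll\eps^{\delta}\norm\phi^2
\end{equation}
for all Hecke eigenfunctions $\phi$ and all non-zero polynomials $Q$ on $G$ of bounded degree, $B$ being a fixed ball. No differential equation is imposed, so \eqref{eq:main4} applies to every microlocal piece of $\phi$. The value $\phi(x)$ only sees the part of $\phi$ in a certain region of phase space, and over each frequency this region is a neighborhood of a hypersurface in $G$. This gives \eqref{eq:main3} without any estimate for spherical functions. We localize with a windowed Fourier transform, an elementary substitute for the calculus of Nelson and Venkatesh \cite{NV}, which Assing and Toma \cite{AT} applied to sup-norms on $\mathrm{GL}(2)$.

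Bounding the mass of tubes by means of Hecke translates is the method of Bourgain--Lindenstrauss \cite{BL} and Silberman--Venkatesh \cite{SV}. From Shem-Tov and Silberman \cite{SS1,SS2} we take the idea of passing to a subvariety of least dimension which carries mass, and then to its stabilizer. Their theorems are qualitative and require the stabilizers to be small, essentially in Marshall's sense. De Faveri and Shem-Tov \cite{dFS} treat a large stabilizer for certain lifts on hyperbolic $4$-manifolds. Our Proposition \ref{prop:padic} handles all proper reductive subgroups. It uses the Hecke algebra of the subgroup together with that of $H$.

\medskip

Two limitations should be stated. The exponent $\delta$ comes from a compactness argument and is not explicit. Thus we do not improve the numerical exponents known for forms of $\mathrm{SL}(2)$, such as those in \cite{IS,RW,KS}. Moreover, compactness of the quotient is used in an essential way, so the non-compact cases of \cite{Ma,BHMM1,BHMM2} are not covered.

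Section \ref{sec:setting} fixes the setting, and Section \ref{sec:convex} proves the convex bounds. Section \ref{sec:padic} contains the $p$-adic analysis, from which \eqref{eq:main4} is derived in Section \ref{sec:nonconc}. The subconvex bounds follow in Section \ref{sec:sub}.

\section{Hecke operators and the local constant}\label{sec:setting}

Let $H\subset\mathrm{SL}_N$ be a non-trivial connected semisimple group over $\Q$ with $H(\Q)\bsl H(\A)$ compact. By Godement's criterion \cite{PR}, the Lie algebra of $H$ then has no non-zero rational nilpotent element. Put $G=H(\R)$. Let $K$ be a maximal compact subgroup, and let $\g=\kk\oplus\p$ be the Cartan decomposition, with its usual inner product. Write $n=\dim\p$ and $r$ for the real rank. For an open compact subgroup $K_0\subset H(\A_\fin)$, the space
\[
M=H(\Q)\bsl H(\A)/K_0
\]
is a finite union of compact quotients $\Gamma\bsl G$. We denote right regular representations by $\pi$, the norm of $L^2(M)$ by $\norm\cdot$, and the $\sigma$-isotypic component for $\sigma\in\widehat K$ by $L^2_\sigma(M)$.

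Fix a Galois number field $F_0$ and a set $\mathcal P$ of primes containing all but finitely many of those which split completely in $F_0$. We assume that, for $p\in\mathcal P$, the group $K_p=H(\Z_p)$ is hyperspecial in $H_p=H(\Q_p)$ and is a direct factor of $K_0$. A \emph{Hecke eigenfunction} is an element of $L^2(M)$ which is an eigenfunction of the spherical Hecke algebra $\HH(H_p)$ for every $p\in\mathcal P$. The Hecke eigenspaces are closed and stable under $\pi(G)$.

The enveloping algebra $\U$ of $\g_\C$ acts by left-invariant differential operators. The principal symbol of $X\in\g$ is $\xi\mapsto i\xi(X)$. Let $P\in\U$ have order $m\ge1$ and a principal symbol which is positive on $\g^*\setminus\{0\}$. A \emph{Hecke--Maass form} is a Hecke eigenfunction with $\norm\phi=1$ and $P\phi=\lambda\phi$, where $\lambda\ge1$. It has \emph{full rank} if it is also an eigenfunction of $\mathcal Z$. For suitable $F_0$, the forms of \cite[Theorem 7.4]{RW} are Hecke--Maass forms in this sense. Constants may depend on $H$, $K$, $K_0$, $\mathcal P$ and the differential operator at hand, but never on $\phi$, $\lambda$ or $\sigma$. The letter $C$ denotes such constants.

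Put $|g|=\mathrm{dist}(K,gK)$ and $B_R=\{g\in G:|g|\le R\}$. There is an $A>0$ such that $B_R$ is covered by $O(e^{AR})$ translates $g_0B_1$ with $g_0\in B_R$. We write
\[
\norm\psi_*^2=\int_G|\psi(g)|^2e^{-(A+1)|g|}\,dg,\qquad\qquad \phi_x(g)=\phi(xg)\quad(x\in H(\A),\ g\in G).
\]
Since $M$ is compact, we have uniformly in $x$ and $R\ge0$
\begin{equation}\label{eq:tails}
\int_{B_R}|\phi_x|^2\,dg\ll e^{AR}\norm\phi^2,\qquad\int_{|g|\ge R}|\phi_x(g)|^2e^{-(A+1)|g|}\,dg\ll e^{-R}\norm\phi^2 .
\end{equation}

\begin{definition}\label{def:B}
For a non-zero $\phi\in C^\infty(M)$, let $\V(\phi)$ be the span of the functions $\phi_x$, $x\in H(\A)$. The \emph{local constant} of $\phi$ is
\[
\B(\phi)=\sup_{0\ne\psi\in\V(\phi)}|\psi(e)|/\norm\psi_* .
\]
\end{definition}

By \eqref{eq:tails} one has $\norm\phi_\infty\ll\B(\phi)\norm\phi$. If $\pi(f)\phi=\phi$ for some $f\in L^2(G)$ supported in $B_R$, then $\psi(e)=\int f\psi$ on $\V(\phi)$, so $\B(\phi)\ll_R\norm f_{L^2(G)}$. This is the comparison with pre-trace inequalities made in the introduction.

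The space $\V(\phi)$ is stable under left translations, and those by elements of $B_1$ change $\norm\cdot_*$ by bounded factors. Hence, if $\B(\phi)<\infty$, point evaluations are continuous on $\V(\phi)$, and every orthonormal basis $(\psi_i)$ of its completion satisfies
\begin{equation}\label{eq:kernel}
\sum_i|\psi_i(g)|^2\asymp\B(\phi)^2,\qquad g\in B_1 .
\end{equation}

\section{Convex bounds for eigenfunctions}\label{sec:convex}

We need convex bounds which are uniform in the $K$-type, and we obtain them by counting Taylor coefficients. The use of analyticity and of an extra variable follows \cite{DF,Lin}, and the trace argument is in the spirit of \cite{Li}. Hecke operators play no role here.

\begin{prop}\label{prop:convex}
Let $0\ne\phi\in C^\infty(M)$ satisfy $P\phi=\lambda\phi$ with $\lambda\ge1$, and put $\mu=\lambda^{1/m}$. Then
\[
\B(\phi)^2\ll\dim(\U_{C\mu}\phi).
\]
\end{prop}

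\begin{proof}
Every $\psi$ in the completion $\overline\V$ of $\V(\phi)$ solves $P\psi=\lambda\psi$. By ellipticity, all derivatives at a point are continuous functionals on $\overline\V$. In particular $\B(\phi)<\infty$.

Choose $z\in\C$ with $z^m=-\lambda$. The function $\psi(g)e^{izt}$ on $G\times\R$ is annihilated by $P+(-i\partial_t)^m$. This operator is elliptic, has analytic coefficients, and does not depend on $\lambda$. By analytic elliptic regularity \cite[Section 7.5]{Ho63}, its solutions on $B_1\times[-1,1]$ extend holomorphically, in exponential coordinates, to a fixed complex ball about $(e,0)$, and are bounded there by a constant times their $L^2$-norm. So $\psi$ extends to a fixed complex ball about $e$, on which $|\psi|\le e^{C\mu}\norm\psi_*$.

Let $\overline\V_k$ be the subspace on which all derivatives of order at most $k$ vanish at $e$. By the Schwarz lemma, $|\psi|\le2^{-k}e^{C\mu}\norm\psi_*$ for $\psi\in\overline\V_k$ on a fixed real neighborhood $B\subset B_1$ of $e$. Choose $k\ll\mu$ with $2^{-k}e^{C\mu}\le1$. An element of $\U$ which kills $\phi$ kills $\overline\V$, so $\overline\V_k$ has codimension at most $\dim\U_k\phi$.

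Take an orthonormal basis $(\psi_i)$ of $\overline\V$ which extends one of $\overline\V_k$. The members lying in $\overline\V_k$ contribute at most $1$ to $\sum_i|\psi_i|^2$ on $B$. Each of the others has $\int_B|\psi_i|^2\ll1$. Integrating \eqref{eq:kernel} over $B$ gives the assertion.
\end{proof}

\begin{cor}\label{cor:convex}
Let $G$ be non-compact, and let $\phi$ and $\mu$ be as in Proposition \ref{prop:convex}.
\begin{enumerate}
\item One has $\B(\phi)^2\ll\mu^{\dim G-1}$. If $\phi$ is an eigenfunction of $\mathcal Z$, then $\B(\phi)^2\ll\mu^{\dim G-\rk H-1}$, where $\rk H$ is the absolute rank.
\item If $P$ commutes with $K$, then $\B(\phi)^2\ll d(\phi)\mu^{n-1}$. If $\phi$ is also an eigenfunction of $\mathcal Z$, then $\B(\phi)^2\ll d(\phi)\mu^{n-r}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $W$ be $\C\phi$ in (1), and the span of the $K$-translates of $\phi$ in (2). The graded $S(\g_\C)$-module $\bigoplus_k\U_kW/\U_{k-1}W$ is generated by $W$. It is annihilated by the symbol of every element of positive order which preserves $W$. If a fixed homogeneous ideal of such symbols has a zero set of dimension $a$, it follows that $\dim\U_kW\ll k^a\dim W$.

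In (1), the symbol of $P$ gives $a=\dim G-1$. The symbols of $\mathcal Z$ cut out the nilpotent cone, which is irreducible of dimension $\dim G-\rk H$ \cite{Ko}. This cone has non-zero real points, so the symbol of $P$ does not vanish on it identically.

In (2), $\kk$ preserves $W$, so the zero set lies in $\p_\C^*$. The symbol of $P$ is non-zero there, which gives $a=n-1$. The symbols of $\mathcal Z$ cut out the nilpotent cone of $\p_\C$, which has dimension $n-r$ \cite{KR}.
\end{proof}

\section{Restriction of Hecke operators to reductive subgroups}\label{sec:padic}

In this section $\lambda,\mu,\nu$ denote cocharacters.

\subsection{Satake parameters}
Let $L$ be a split connected reductive group over $\Z_p$, with cocharacter lattice $X_L$, roots $\Phi_L$, Weyl group $W_L$ and dominant cone $X_L^+$. Write $L_p=L(\Q_p)$, $K_L=L(\Z_p)$, and
\[
\varrho_L(\nu)=\tfrac14\sum_{\alpha\in\Phi_L}|\pr{\alpha,\nu}|,\qquad\tau^L_\nu=p^{-\varrho_L(\nu)}\mathbf 1_{K_L\nu(p)K_L}\in\HH(L_p).
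\]
On $X_L^+$ the function $\varrho_L$ agrees with the half sum $\rho_L$ of the positive roots. For a set $I$ of simple roots and any $\nu\in X_L$ put
\[
\ch^I_\nu=\sum_{w\in W_I}\mathrm{sgn}(w)\,e^{w(\nu+\rho_I^\vee)-\rho_I^\vee}\prod_{\alpha\in\Phi_I^+}(1-e^{-\alpha^\vee})^{-1}\in\Z[X_L].
\]
This equals $e^\nu$ if $W_I$ fixes $\nu$. It vanishes if $\nu+\rho_I^\vee$ is orthogonal to a root in $\Phi_I$. We omit $I$ when it consists of all simple roots.

By Macdonald's formula \cite{Mac,Gr}, the Satake transform of $\tau_\nu^L$, $\nu\in X_L^+$, is
\begin{equation}\label{eq:mac}
\ch_\nu+p^{-1}\sum_{\nu'\in\Conv(W_L\nu)\setminus W_L\nu}c_{\nu\nu'}(p^{-1})\,e^{\nu'},
\end{equation}
where the polynomials $c_{\nu\nu'}$ depend only on the root datum. Consequently $\tau^L_\nu*(\tau^L_\nu)^*$ is a linear combination of the $\tau^L_{\nu'}$ with $\nu'\in\Conv(W_L\nu)+\Conv(-W_L\nu)$, and the coefficients are bounded independently of $p$.

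The characters of $\HH(L_p)$ are the evaluations $\omega_t$ of the Satake transform at points $t\in\mathrm{Hom}(X_L,\C^\times)$. We choose $t$ in its Weyl orbit so that $|t(\nu)|=p^{\pr{\eta,\nu}}$ with $\eta$ dominant, and call $\eta$ the \emph{exponent}. We call $\omega_t$ \emph{positive} if $\omega_t(f^**f)\ge0$ for all $f\in C_c(L_p/K_L)$. Every character in the joint spectrum of $\HH(L_p)$ on the $K_L$-fixed vectors of a unitary representation is positive.

The following is the spherical case of the ``fundamental parallelepiped'' bound. It is known, see \cite{JLLM} and the introduction of \cite{Ci}. We include the usual deformation argument.

\begin{lem}\label{lem:fpp}
The exponent of a positive character satisfies $\eta=-w_0\eta$, where $w_0$ is the longest element of $W_L$, and $\pr{\eta,\gamma^\vee}\le1$ for every simple root $\gamma$.
\end{lem}

\begin{proof}
Positivity gives $\omega_t(f^*)=\overline{\omega_t(f)}$, so that $wt=\bar t^{-1}$ for some $w\in W_L$. Hence $w\eta=-\eta$ and $\eta=-w_0\eta$.

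Let $\Theta$ be the set of simple roots with $\pr{\eta,\gamma^\vee}\le1$, and suppose that $\Theta$ omits a simple root. Let $\varpi\neq0$ be the sum of the positive roots outside $\Phi_\Theta$, and put $t_u=tp^{u\varpi}$ for $u\ge0$. The set $\Theta$ is stable under $-w_0$, and $w\in w_0W_\Theta$. So $w\varpi=-\varpi$ and $wt_u=\bar t_u^{-1}$. Moreover, the stabilizer of $t_u$ lies in $W_\Theta$, and $|t_u(\alpha^\vee)|>p$ for all positive roots $\alpha\notin\Phi_\Theta$.

Let $\mathcal I$ be the Iwahori--Hecke algebra in Bernstein's presentation \cite{Lu}, and let $\mathcal I_\Theta$ be its parabolic subalgebra. Let $V_u^\Theta$ be the irreducible spherical $\mathcal I_\Theta$-module with central character $t_u$. It is a twist of $V^\Theta_0$, so the dimension of $V_u=\mathcal I\otimes_{\mathcal I_\Theta}V_u^\Theta$ does not depend on $u$.

We claim that $V_u$ is irreducible. Its $\C[X_L]$-weights lie in the disjoint sets $yW_\Theta t_u$, where $y$ runs through the minimal representatives of $W_L/W_\Theta$. Accordingly $V_u=\bigoplus_yV_{u,y}$, with $V_{u,1}=V_u^\Theta$. If $\alpha$ is simple and $s_\alpha y<y$, then $y^{-1}\alpha\notin\Phi_\Theta$. The intertwiner $T_\alpha(1-e^{-\alpha^\vee})-(p-1)$ has square $(p-e^{\alpha^\vee})(p-e^{-\alpha^\vee})$, so it maps $V_{u,y}$ injectively to $V_{u,s_\alpha y}$. Thus every non-zero submodule meets $V_u^\Theta$, and therefore equals $V_u$.

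The module $V_u$ is spherical. It follows that the Hermitian form $\omega_{t_u}(f'^**f)$ on $\mathcal I*\mathbf 1_{K_L}$ has as its radical the annihilator of the spherical vector. So these forms have constant finite rank. They depend continuously on $u$, and the one at $u=0$ is positive semidefinite. Hence all of them are, and each $V_u$ is a $*$-representation of $\mathcal I$.

In a $*$-representation the standard generators of $\mathcal I$ have norm at most $p$. So every element of the center $\C[X_L]^{W_L}$ is bounded on $\{t_u:u\ge0\}$. This is impossible, because $t_u$ leaves every compact set.
\end{proof}

\subsection{The local estimate}
Now let $H$ be split semisimple over $\Z_p$, and let $L\subsetneq H$ be a closed split connected reductive subgroup, with split maximal tori $T_L\subset T$. We write $X,\Phi,W,\varrho,\rho,\tau_\lambda$ for the objects attached to $H$. The two root data, together with the inclusion $X_L\subset X$ of a saturated sublattice, will be called the \emph{type} of $L\subset H$. For a character $\omega_t$ of $\HH(L_p)$ and $\tau\in\HH(H_p)$ put $\ell_t(\tau)=\omega_t(\tau|_{L_p})$.

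\begin{prop}\label{prop:padic}
Fix a type and $\theta>0$. There are a finite set $\Lambda\subset X$ and a number $p_0$ with the following property. If $p\ge p_0$, and $\omega_s$, $\omega_t$ are positive characters of $\HH(H_p)$, $\HH(L_p)$, then
\[
\sum_{\lambda\in\Lambda}\frac{|\omega_s(\tau_\lambda)-\ell_t(\tau_\lambda)|^2}{1+|\ell_t(\tau_\lambda*\tau_\lambda^*)|}\ge p^{-\theta}.
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence of primes $p\to\infty$, with positive characters $\omega_s,\omega_t$, along which every fixed $\lambda$ eventually satisfies
\begin{equation}\label{eq:hyp}
|\omega_s(\tau_\lambda)-\ell_t(\tau_\lambda)|^2\le p^{-\theta}\big(1+|\ell_t(\tau_\lambda*\tau_\lambda^*)|\big).
\end{equation}
By Lemma \ref{lem:fpp} the exponents of $s$ and $t$ are bounded. So we may assume that they converge to $\zeta$ and $\eta$, which again satisfy the conclusions of that lemma. Put $s'=p^{-\zeta}s$ and $t'=p^{-\eta}t$. At each fixed cocharacter these have absolute value $p^{o(1)}$. Let $J$ be the set of simple roots of $H$ orthogonal to $\zeta$, and $I$ the set of simple roots of $L$ orthogonal to $\eta$. In what follows cocharacters are fixed as $p\to\infty$, and $a\approx a'$ means that $a-a'=O(p^{-c})$ for some $c>0$.

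\smallskip
\emph{Step 1: leading terms.} On the real cone $\mathcal C_L$ spanned by $X_L^+$ define
\[
\beta(\nu)=\pr{\eta,\nu}+\varrho_L(\nu)-\varrho(\nu).
\]
For trivial $\omega_t$ this is the function governing Hecke returns in \cite{Ma}. By the Cartan decomposition,
\[
\tau_\lambda|_{L_p}=\sum_{\nu\in W\lambda\cap X_L^+}p^{\varrho_L(\nu)-\varrho(\nu)}\tau_\nu^L.
\]
For dominant $\lambda$, the terms of $\ch_\lambda$ on which $\zeta$ is largest add up to $\ch^J_\lambda$. Hence \eqref{eq:mac} gives
\begin{equation}\label{eq:lead}
\omega_s(\tau_\lambda)=p^{\pr{\zeta,\lambda}}\big(\ch^J_\lambda(s')+O(p^{-c})\big),\qquad
\ell_t(\tau_\lambda)=\sum_{\nu\in W\lambda\cap X_L^+}p^{\beta(\nu)}\big(\ch^I_\nu(t')+O(p^{-c})\big).
\end{equation}

If $\rk L<\rk H$, choose a dominant $\mu\in X$ with $W\mu\cap X_L=\emptyset$. If $\rk L=\rk H$, put $\mu=2\rho^\vee$. Let $\mathcal C=\Conv(W\mu\cup-W\mu)$. Since $\zeta=-w_0\zeta$, the maximum of $\zeta$ on $\mathcal C$ is $\pr{\zeta,\mu}$. Put
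\[
b=\max\Big(\pr{\zeta,\mu},\ \max_{\mathcal C\cap\mathcal C_L}\beta\Big)\ge0 .
\]
Let $k\ge1$ be an integer and let $\lambda\in X\cap k\mathcal C$ be dominant. Then $\tau_\lambda*\tau_\lambda^*$ involves only cocharacters in $2k\mathcal C$, so $|\ell_t(\tau_\lambda*\tau_\lambda^*)|\le p^{2kb+o(1)}$. Dividing by $p^{kb}$, we obtain from \eqref{eq:hyp} and \eqref{eq:lead}
\begin{equation}\label{eq:compare}
\mathbf 1_{\pr{\zeta,\lambda}=kb}\,\ch^J_\lambda(s')\approx\sum_{\nu\in W\lambda\cap X_L^+,\ \beta(\nu)=kb}\ch^I_\nu(t').
\end{equation}

\smallskip
\emph{Step 2: extrapolation.} For any $\lambda,\lambda_*\in X$, the sequence $\Z\ni N\mapsto\ch^J_{N\lambda+\lambda_*}(s')$ satisfies the linear recurrence with characteristic roots $s'(w\lambda)$, $w\in W_J$. The same holds for $\ch^I$ and $t'$. All these roots have absolute value $p^{o(1)}$. Running the recurrence backwards, we see that if a fixed linear combination of such sequences is $\approx0$ for each large $N$, then it is $\approx0$ for $N=0$.

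Apply this to \eqref{eq:compare} with $N\lambda$ and $Nk$ in place of $\lambda$ and $k$. As $\ch_0^J=\ch_0^I=1$, we obtain an equality of integers,
\begin{equation}\label{eq:count}
\mathbf 1_{\pr{\zeta,\lambda}=kb}=\#\{\nu\in W\lambda\cap X_L^+:\beta(\nu)=kb\},
\end{equation}
valid for all dominant $\lambda\in X\cap k\mathcal C$.

We claim that $\pr{\zeta,\mu}=b$. If not, then $b$ is the maximum of $\beta$ on $\mathcal C\cap\mathcal C_L$. It is attained at a rational point $\nu/k$ with $\nu\in X_L^+$, since $\beta$ is linear on each of finitely many rational polytopes covering this set. By \eqref{eq:count}, the dominant conjugate $\lambda\in k\mathcal C$ of $\nu$ has $\pr{\zeta,\lambda}=kb$. This contradicts $\pr{\zeta,\mu}<b$.

Now \eqref{eq:count} with $\lambda=\mu$ and $k=1$ produces a $\nu\in W\mu\cap X_L^+$ with $\beta(\nu)=b$. If $\rk L<\rk H$, this contradicts the choice of $\mu$.

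\smallskip
\emph{Step 3: equal rank.} We now have $T_L=T$ and $\Phi_L\subsetneq\Phi$. Change the positive system of $\Phi$, and conjugate $s$, $\zeta$ and $J$ accordingly, so that $\nu=\mu$. Then $\Phi_L^+=\Phi_L\cap\Phi^+$. On the dominant chamber of $H$, the function $\beta$ agrees with the linear form
\[
\xi=\eta+\rho_L-\rho .
\]
For a simple root $\alpha$ of $H$, the cocharacter $\mu-\alpha^\vee$ is dominant and lies in $\mathcal C$. Hence $\pr{\xi,\alpha^\vee}\ge0$. If equality holds, then \eqref{eq:count} for $\mu-\alpha^\vee$ gives $\alpha\in J$. Thus $\xi$ is dominant, and the set $J_0$ of simple roots orthogonal to $\xi$ is contained in $J$.

For a simple root $\gamma$ of $L$, let $\hgt\gamma^\vee$ be the height of $\gamma^\vee$ among the coroots of $H$. By Lemma \ref{lem:fpp},
\begin{equation}\label{eq:height}
0\le\pr{\xi,\gamma^\vee}=\pr{\eta,\gamma^\vee}+1-\hgt\gamma^\vee\le2-\hgt\gamma^\vee .
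\end{equation}
The equality in the middle shows that $I\subset J_0$.

Suppose that all simple roots of $L$ were simple for $H$. Then some fundamental coweight $\varpi^\vee$ of $H$ would be orthogonal to $\Phi_L$, hence to $\eta$ and $\rho_L$. This would give $\pr{\xi,\varpi^\vee}<0$, which is impossible for dominant $\xi$. So there is a simple root $\gamma$ of $L$ with $\hgt\gamma^\vee\ge2$. By \eqref{eq:height},
\[
\gamma^\vee=\alpha_1^\vee+\alpha_2^\vee\quad\text{for two adjacent simple roots }\alpha_1,\alpha_2\in J_0 .
\]

Put $E=\Phi_{J_0}^+\setminus\Phi_L$ and $\lambda_*=-\sum_{\alpha\in E}\alpha^\vee$. For large $N$, the cocharacter $\lambda=N\mu+\lambda_*$ is dominant, lies in $N\mathcal C$, and has $\pr{\zeta,\lambda}=\beta(\lambda)=Nb$. By \eqref{eq:count}, the sum in \eqref{eq:compare} then consists of the single term $\nu=\lambda$. Extrapolating to $N=0$ gives
\begin{equation}\label{eq:final}
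\ch^J_{\lambda_*}(s')\approx\ch^I_{\lambda_*}(t').
\end{equation}
The reflections in the roots of $I$ permute $E$. So the right side equals $t'(\lambda_*)$, which has absolute value $p^{o(1)}$. We show that the left side vanishes, which is the desired contradiction.

Since $J_0\subset J$, it suffices to prove that $\kappa=\lambda_*+\rho_{J_0}^\vee$ is orthogonal to a root in $\Phi_{J_0}$. We use a classical argument of Kostant. Note that $\kappa$ is half the sum of the coroots of $\Psi=(\Phi^+_{J_0}\setminus E)\cup(-E)$. If $\kappa$ is regular, let $\Psi'$ be the positive system of $\Phi_{J_0}$ for which it is dominant. Then $\kappa-\rho^\vee_{\Psi'}$ is dominant, and it is minus the sum of the coroots of $\Psi'\setminus\Psi$. So it vanishes, and $\Psi=\Psi'$ is a positive system.

As $\gamma\in\Psi$, one of the $\alpha_i$, say $\alpha_1$, lies in $\Psi$, and hence in $\Phi_L$. Since $\gamma$ is simple for $L$, we have $\alpha_2\notin\Phi_L$. Therefore $s_{\alpha_1}\alpha_2\in E\subset-\Psi$. But the coroot of $s_{\alpha_1}\alpha_2$ is $\gamma^\vee+a\alpha_1^\vee$ with $a\ge0$, which is positive for $\Psi$. So $\kappa$ is not regular.
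\end{proof}

\subsection{The mass near a closed orbit}
We return to the global group $H$. Let $L\subset H$ be a $\Q$-subgroup. Let $p\in\mathcal P$, $p\ge p_0$, be a prime at which $L\subset H$ has the type fixed in Proposition \ref{prop:padic}. Put $S_p=\bigcup_{\lambda\in\Lambda}K_p\lambda(p)K_p$, and write $\A^p$ for the adeles away from $p$. For a Borel set $U'\subset H(\A^p)$ which is left invariant under $L(\A^p)$, put
\[
U=U'\times L_pK_p,\qquad U_p=U'\times(L_pS_p\setminus L_pK_p).
\]

\begin{cor}\label{cor:mass}
If $\phi$ is a Hecke eigenfunction and both integrals below are finite, then
\[
\int_{L(\Q)\bsl U_p}|\phi|^2\ge|\Lambda|^{-1}p^{-\theta}\int_{L(\Q)\bsl U}|\phi|^2 .
\]
\end{cor}

\begin{proof}
Consider the unitary representation $\pi$ of $H_p$ on $L^2(L(\Q)\bsl(U'\times H_p))$. Let $\Pi$ be the projection onto the space $\mathcal W$ of $K_p$-invariant functions supported in $U$. Since $L_pK_p/K_p=L_p/K_L$, we can identify $\mathcal W$ with the $K_L$-fixed vectors in the unitary representation of $L_p$ on $L^2(L(\Q)\bsl(U'\times L_p))$. Under this identification, $\Pi\pi(\tau)\Pi$ is the action of $\tau|_{L_p}$, for every $\tau\in\HH(H_p)$. Thus these operators generate a commutative $C^*$-algebra, on whose spectrum $\Pi\pi(\tau)\Pi$ takes the values $\ell_t(\tau)$ with $\omega_t$ positive.

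Let $\phi_0$ and $\phi_1$ be the restrictions of $\phi$ to $U$ and $U_p$. Let $\omega_s$ be the Hecke character of $\phi$ at $p$, which is positive. For $\lambda\in\Lambda$ define operators on $\mathcal W$ by
\[
A_\lambda=\omega_s(\tau_\lambda)-\Pi\pi(\tau_\lambda)\Pi,\qquad N_\lambda=1+\Pi\pi(\tau_\lambda)\pi(\tau_\lambda)^*\Pi .
\]
The eigenvalue equation, restricted to $U$, reads $A_\lambda\phi_0=\Pi\pi(\tau_\lambda)\phi_1$. As $N_\lambda^{-1/2}\Pi\pi(\tau_\lambda)$ is a contraction, we get $\|N_\lambda^{-1/2}A_\lambda\phi_0\|\le\norm{\phi_1}$. On the other hand, Proposition \ref{prop:padic} says that $\sum_\lambda A_\lambda^*N_\lambda^{-1}A_\lambda\ge p^{-\theta}$. Hence $p^{-\theta}\norm{\phi_0}^2\le|\Lambda|\norm{\phi_1}^2$.
\end{proof}

\section{Non-concentration of Hecke eigenfunctions near subvarieties}\label{sec:nonconc}

Let $\C[H]_k$ be the space of functions on $H$ given by polynomials of degree at most $k$ in the matrix entries, with a fixed norm.

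\begin{thm}\label{thm:nonconc}
For every $k$ there is a $\delta>0$ such that
\[
\int_{\{g\in B_1\,:\,|Q(g)|\le\eps\norm Q\}}|\phi(xg)|^2\,dg\ll_k\eps^\delta\norm\phi^2
\]
for all Hecke eigenfunctions $\phi$, all $x\in H(\A)$, all $0\ne Q\in\C[H]_k$ and all $\eps>0$.
\end{thm}

We need many split primes in a field which is not known in advance. Chebyshev's classical argument provides enough of them.

\begin{lem}\label{lem:primes}
Let $f\in\Z[x]$ be monic of degree $d\ge1$, with coefficients bounded by $a$. Let $Y\ge2a+2$ be an integer which is large in terms of $d$. Then $\prod_{Y<i\le2Y}f(i)$ has more than $Y^{1/2}$ distinct prime factors, all at most $Y^{d+1}$.
\end{lem}

\begin{proof}
The roots of $f$ have modulus at most $Y/2$, so $(Y/2)^d\le|f(i)|\le(3Y)^d\le Y^{d+1}$. Extend the $p$-adic valuation $v_p$ to $\overline\Q$. For a root $z$, let $i_z$ maximize $v_p(i-z)$. For $i\neq i_z$ we have $v_p(i-z)\le v_p(i-i_z)$. Therefore
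\[
\sum_iv_p(i-z)\le v_p\big((Y-1)!\big)+v_p(f(i_z))\le\frac Y{p-1}+\frac{d\log3Y}{\log p}.
\]
If $\mathcal S$ is the set of prime factors, it follows that
\[
dY\log(Y/2)\le dY\sum_{p\in\mathcal S}\frac{\log p}{p-1}+|\mathcal S|\,d^2\log3Y.
\]
If $|\mathcal S|\le Y^{1/2}$, the right side is at most $(\frac12+o(1))\,dY\log Y$ by Mertens' estimate, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonconc}]
We may assume that $Q$ is real. Choose a compact set $\Omega_0\subset G$, and a finite union $\Omega_\fin$ of cosets $yK_0$, with $H(\A)=H(\Q)(\Omega_0\times\Omega_\fin)$. Put $\Omega_\infty=\Omega_0B_1$ and $\Omega=\Omega_\infty\times\Omega_\fin$. We may take $x\in\Omega_0\times\Omega_\fin$, and translation by $x_\infty$ changes $\norm Q$ by a bounded factor. So it suffices to bound the integral of $|\phi|^2$ over $\{g\in\Omega:|Q(g_\infty)|\le\eps\norm Q\}$.

Suppose that no $\delta$ works. Then there are normalized Hecke eigenfunctions $\phi_j$, polynomials $Q_j$ of norm one, and $\eps_j>0$ such that
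\begin{equation}\label{eq:heavy}
m_j\big(\{g\in\Omega_\infty:|Q_j(g)|\le\eps_j\}\big)\ge j\,\eps_j^{1/j},\qquad\text{where }m_j(E)=\int_{E\times\Omega_\fin}|\phi_j|^2 .
\end{equation}
The measures $m_j$ have bounded total mass, so $\eps_j\to0$.

\smallskip
\emph{Step 1: two fields.} Fix a non-principal ultrafilter. Statements about $j$ are understood to hold for almost all $j$ with respect to it. Call a real sequence $(a_j)$ \emph{tame} if $|a_j|\le\eps_j^{-c}$ for every $c>0$, and \emph{negligible} if $|a_j|\le\eps_j^c$ for some $c>0$. The tame sequences modulo the negligible ones form a field $\K$, a variant of Robinson's asymptotic numbers. The sequences of rational numbers with tame numerators and denominators form a subfield $\F\subset\K$. Every sequence $g_j\in\Omega_\infty$ defines a point of $H(\K)$.

Let $Z\subset H_\K$ be Zariski closed. A sequence of Borel sets $E_j\subset\Omega_\infty$ is \emph{close to} $Z$ if every sequence $g_j\in E_j$ defines a point of $Z(\K)$. We call $Z$ \emph{light} if $m_j(E_j)$ is negligible whenever $(E_j)$ is close to $Z$, and \emph{heavy} otherwise.

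The empty set is light. So is the union of two light sets $Z_1,Z_2$. To see this, lift finite systems of equations for $Z_1$ and $Z_2$ to sequences of real polynomials, and split $E_j$ according to which system has the smaller maximal absolute value. One part is close to $Z_1$ and the other to $Z_2$.

The $Q_j$ define a non-zero element of $\K[H]$, whose zero set is heavy by \eqref{eq:heavy}. So the least dimension $d_0$ of a heavy set is less than $\dim H$, and it is attained by an irreducible one.

\smallskip
\emph{Step 2: the rational stabilizer.} For a closed $Z\subset H_\K$ let $\Stab(Z)=\{h\in H(\overline\K):hZ\subset Z\}$. This is a closed subgroup. If $Z$ is defined by equations of degree at most $k'$, then so is $\Stab(Z)$. Expanding the latter equations in a basis of $\overline\K$ over $\F$, we obtain equations over $\F$ of degree at most $k'$. Their zero set $L(Z)$ is the largest $\F$-closed subset of $\Stab(Z)$, and is therefore a subgroup.

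Among the irreducible heavy sets of dimension $d_0$, fix $Z$ with $\dim L(Z)$ maximal. Let $L\subsetneq H_\F$ be the identity component of $L(Z)$. Left translation preserves degrees. So by B\'ezout's theorem there is a $C_0$ such that $L(bZ)$ has at most $C_0$ geometric components for every $b\in H(\K)$. Choose sets $E_j$ close to $Z$ such that $m_j(E_j)$ is not negligible. By inner regularity we may take them compact.

The group $L$ is reductive. Otherwise its Lie algebra would contain a non-zero nilpotent matrix over $\F$, and the terms of this sequence would contradict Godement's criterion. Hence $H/L$ is affine. So there are a rational representation $V$ of $H$ over $\Q$ and a vector $v\in V(\F)$ with stabilizer $L$.

\smallskip
\emph{Step 3: split primes.} Choose a finite extension $\F[x]/(f)$ of $\F$ which contains $F_0$, and over which $L$ and $H$ have split maximal tori $T_L\subset T$. This fixes a type. After scaling $x$, we may assume that $f$ is given by monic polynomials $f_j\in\Z[x]$ of some degree $d$. Put $\theta=1/(4d+4)$, and take $\Lambda$ and $p_0$ from Proposition \ref{prop:padic}.

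By spreading out \cite[Section 3.1]{Co}, there is a finitely generated subring $\mathcal R\subset\F$ with the following properties. The data $H$, $V$, $v$, $f$ are defined over $\mathcal R$, and the discriminant of $f$ is a unit. The group $H$ and the stabilizer of $v$ are reductive group schemes with connected fibers. The ring $\mathcal R[x]/(f)$ contains the integers of $F_0$, and the split tori and root data extend over it.

Since $\mathcal R$ is finitely presented, taking $j$-th terms defines homomorphisms $\mathcal R\to\Z[1/D_j]$, with $D_j$ tame. Let $v_j\in V(\Q)$ be the image of $v$, and $L_j\subset H$ its stabilizer. We make $D_j$ divisible by a fixed finite set of primes. It consists of the primes below $p_0$, the completely split primes missing from $\mathcal P$, and the primes at which $K_p$ is not a direct factor of $\Omega_\fin$.

Suppose that $p\nmid D_j$ divides a value of $f_j$. By Hensel's lemma, the homomorphism $\mathcal R\to\Z_p$ extends to $\mathcal R[x]/(f)$. Hence $p\in\mathcal P$, and $L_j\subset H$ is split of the fixed type over $\Z_p$.

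Choose a tame sequence of integers $a_j\to\infty$ which exceeds $D_j$, the absolute values of the coefficients of $f_j$, and $1/m_j(E_j)$. Lemma \ref{lem:primes} with $Y=a_j^8$ gives a set $\mathcal P_j$ of at least $Y^{1/2}/2$ such primes, all at most $Y^{d+1}$. Thus
\begin{equation}\label{eq:gain}
\sum_{p\in\mathcal P_j}p^{-\theta}\ge\tfrac12Y^{1/4}=\tfrac12a_j^2 .
\end{equation}

\smallskip
\emph{Step 4: unfolding.} Put $U_j=L_j(\A)(E_j\times\Omega_\fin)$. For $p\in\mathcal P_j$ this set has the form $U'\times L_j(\Q_p)K_p$. Let $U_{j,p}$ be the corresponding set in Corollary \ref{cor:mass}. The $U_{j,p}$ are pairwise disjoint, because $p$ is the only prime of $\mathcal P_j$ at which the component of a point of $U_{j,p}$ lies outside $L_j(\Q_p)K_p$. We have
\begin{equation}\label{eq:unfold}
\sum_{p\in\mathcal P_j}\int_{L_j(\Q)\bsl U_{j,p}}|\phi_j|^2\le\int_\Omega|\phi_j(g)|^2\,\mathcal N_j(g)\,dg,
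\end{equation}
where $\mathcal N_j(g)$ counts the $\gamma\in L_j(\Q)\bsl H(\Q)$ with $\gamma g\in\bigcup_pU_{j,p}$.

Such a coset is determined by the vector $y=\gamma^{-1}v_j\in V(\Q)$. We have $y=gg'^{-1}v_j$ for some $p\in\mathcal P_j$ and some $g'\in E_j\times\Omega_\fin S_p$. So the size and the denominator of $y$ are bounded by a tame sequence, uniformly in $g\in\Omega$. Thus $y$ lies in a set $\Xi_j$ of tame cardinality, whose elements have uniformly tame height. Moreover, $g_\infty$ lies in the compact set
\[
E_j(y)=\{h\in\Omega_\infty:y\in hE_j^{-1}v_j\}.
\]
In particular, the integrals in \eqref{eq:unfold} are finite. The same argument applies to the integral over $L_j(\Q)\bsl U_j$.

The map $\Omega\to L_j(\Q)\bsl H(\A)$ has fibers of bounded size, so this last integral is $\gg m_j(E_j)\ge1/a_j$. By Corollary \ref{cor:mass} and \eqref{eq:gain}, the left side of \eqref{eq:unfold} is therefore $\gg a_j$, which tends to infinity. It remains to show that the right side is bounded.

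\smallskip
\emph{Step 5: overlaps.} For each $j$ choose $C_0+1$ distinct vectors $y_{0,j},\dots,y_{C_0,j}\in\Xi_j$ which maximize the measure of $E_j'=\bigcap_iE_j(y_{i,j})$. If $\Xi_j$ has fewer elements, put $E'_j=\emptyset$. The right side of \eqref{eq:unfold} is at most
\[
C_0\,m_j(\Omega_\infty)+|\Xi_j|^{C_0+2}\,m_j(E_j').
\]
So it suffices to show that $m_j(E_j')$ is negligible, and we may assume that $E_j'\ne\emptyset$.

The chosen vectors define distinct points $y_i\in V(\F)$, and $y_i=b_iv$ for some $b_i\in H(\K)$. Let $g\in H(\K)$ be defined by a sequence in $E_j'$. Then $y_i=gg_i^{-1}v$ with $g_i\in Z(\K)$. Hence $b_i^{-1}gg_i^{-1}\in L(\K)$, and $g\in b_iZ$. Thus $(E_j')$ is close to $Z'=\bigcap_ib_iZ$.

Suppose that $Z'$ is heavy. By the minimality of $d_0$, all the irreducible sets $b_iZ$ then equal $Z'$. Consequently the transporters
\[
\{h\in H:hy_0=y_i\}=b_iLb_0^{-1},\qquad 0\le i\le C_0,
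\]
are contained in $\Stab(Z')$. They are $\F$-closed, so they lie in $L(Z')$. They are disjoint and irreducible, and their dimension $\dim L$ is at least $\dim L(Z')$ by the choice of $Z$. So $L(Z')$ has more than $C_0$ components, a contradiction. Hence $Z'$ is light, and $m_j(E'_j)$ is negligible.
\end{proof}

\section{Subconvex bounds on $\Gamma\bsl G$}\label{sec:sub}

\subsection{General framework}
Let $\g'\neq0$ be an ideal of $\g$, with orthonormal basis $X_1,\dots,X_d$, and put $\Delta'=-\sum X_i^2$. Let $D$ be an element of order $m\ge1$ of the enveloping algebra of $\g'_\C$, with principal symbol $q$. We assume:
\begin{equation}\label{eq:NC}
q\text{ is not constant on any non-zero coadjoint orbit of $G$ in }(\g')^* .
\end{equation}

\begin{thm}\label{thm:general}
There is a $\delta>0$ with the following property. Let $T\ge1$, and let $\phi$ be a smooth Hecke eigenfunction with $\norm\phi=1$ and $D\phi=c\phi$. Suppose that either
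\begin{enumerate}
\item[(i)] $|c|\ge T^m$, or
\item[(ii)] the spectral measure of $\phi$ for $\Delta'$ is supported in $[T^2,\infty)$.
\end{enumerate}
Then $\norm\phi_\infty\ll T^{-\delta}\B(\phi)$.
\end{thm}

\begin{proof}
We may assume that $T$ is large and that $\B(\phi)<\infty$. Put $s=T^{-1/2}$. For $\chi\in C_c^\infty(\g')$ and a locally bounded function $F$ on $\g'$ with values in a Hilbert space, define
\[
\FF_\chi F(\xi)=(2\pi s)^{-d/2}\int_{\g'}\chi(X/s)F(X)e^{-i\xi(X)}\,dX,\qquad\xi\in(\g')^*.
\]
By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int\norm{\FF_\chi F(\xi)}^2d\xi=\int|\chi(X)|^2\norm{F(sX)}^2dX .
\end{equation}
Fix a real even $\chi$ with $\norm\chi_{L^2}=1$, supported in the unit ball, and a point $x\in H(\A)$.

\smallskip
\emph{Step 1: localization in frequency.} Choose an orthonormal basis $(\psi_i)$ of the completion of $\V(\phi)$ consisting of elements of $\V(\phi)$. Put
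\[
u(X)=\phi_{x\exp X}\in\V(\phi),\qquad\Psi(X)=(\psi_i(\exp X))_i\in\ell^2 .
\]
For every small $X$,
\[
\phi(x)=u(-X)(\exp X)=\sum_i\pr{u(-X),\psi_i}_*\,\psi_i(\exp X).
\]
Integrate this against $s^{-d}\chi(X/s)^2$ and apply Parseval's formula. This gives
\begin{equation}\label{eq:pair}
|\phi(x)|\le\int\norm{\FF_\chi u(\xi)}_*\norm{\FF_\chi\Psi(\xi)}\,d\xi .
\end{equation}
By \eqref{eq:tails}, \eqref{eq:kernel} and \eqref{eq:planch}, the two factors have $L^2(d\xi)$-norms $O(1)$ and $O(\B(\phi))$.

Each $\psi_i$ solves $D\psi_i=c\psi_i$. In exponential coordinates $D=\sum_{|\alpha|\le m}c_\alpha(X)(-i\partial)^\alpha$, with smooth coefficients and $\sum_{|\alpha|=m}c_\alpha(0)\xi^\alpha=q(\xi)$. Integration by parts therefore gives
\[
(q(\xi)-c)\,\FF_\chi\Psi(\xi)=\sum_{|\alpha|\le m}\xi^\alpha\FF_{\chi_\alpha}\Psi(\xi).
\]
Here the $\chi_\alpha$ are independent of $\xi$ and supported in the unit ball. Their $L^2$-norms are $O(s)$ for $|\alpha|=m$, and $O(s^{|\alpha|-m})$ for $|\alpha|<m$. Hence
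\[
\int\frac{|q(\xi)-c|^2}{(T+|\xi|)^{2m}}\norm{\FF_\chi\Psi(\xi)}^2d\xi\ll T^{-1}\B(\phi)^2 .
\]
So the complement of
\[
\Sigma=\{\xi:|q(\xi)-c|\le T^{-1/4}(T+|\xi|)^m\}
\]
contributes $O(T^{-1/4}\B(\phi))$ to \eqref{eq:pair}. It remains to prove, for some $\delta>0$, that
\begin{equation}\label{eq:goal}
\int_\Sigma\norm{\FF_\chi u(\xi)}_*^2\,d\xi\ll T^{-\delta}.
\end{equation}

\smallskip
\emph{Step 2: passage to right translates.} Let $R=\eps\log T$, with a small $\eps>0$ to be chosen at the end. The constants $C$ below do not depend on $\eps$. By \eqref{eq:tails} and \eqref{eq:planch}, the region $|g|>R$ contributes $O(T^{-\eps})$ to \eqref{eq:goal}.

For $\chi'\in C_c^\infty(\g')$, let $\phi^{\chi'}_\xi\in L^2(M)$ be the transform $\FF_{\chi'}$ of $Y\mapsto\pi(\exp Y)\phi$, evaluated at $\xi$. This is a Hecke eigenfunction, and $\int\|\phi_\xi^{\chi'}\|^2d\xi=\norm{\chi'}_{L^2}^2$. The substitution $X=\Ad(g)Y$ has Jacobian one and gives
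\[
\FF_\chi u(\xi)(g)=\phi^{\chi\circ\Ad g}_{\xi\circ\Ad g}(xg).
\]
So the region $B_R$ contributes at most
\[
\int\!\!\int_{E_\xi}\big|\phi_\xi^{\chi\circ\Ad g}(xg)\big|^2dg\,d\xi,\qquad E_\xi=\{g\in B_R:\xi\circ\Ad g^{-1}\in\Sigma\}.
\]

We remove the dependence of the window on $g$. Choose $\chi_0$ equal to one on the supports of all $\chi\circ\Ad g$ with $g\in B_R$. We may take it supported in a ball of radius $e^{CR}$, with Sobolev norm $\norm{\chi_0}_{H^1}\le e^{CR}$. By Fourier inversion,
\[
\chi(\Ad(g)Y)=\int a(g,\nu)\,\chi_0(Y)e^{i\nu(Y)}\,d\nu,\qquad|a(g,\nu)|\ll e^{CR}(1+|\nu|)^{-d-2}.
\]
By Minkowski's inequality, it now suffices to show that
\begin{equation}\label{eq:goal2}
\int\!\!\int_{E_\xi}|\phi^{\chi'}_\xi(xg)|^2dg\,d\xi\ll e^{CR}\,T^{-\delta_1}\norm{\chi'}_{H^1}^2
\end{equation}
for every $\chi'$ supported in that ball, with $\delta_1>0$ independent of $\eps$. A small $\eps$ then gives \eqref{eq:goal}.

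\smallskip
\emph{Step 3: non-concentration.} The functions $Q_\xi(g)=q(\xi\circ\Ad g^{-1})-c$ lie in a fixed space $\C[H]_k$. By \eqref{eq:NC}, $Q_\xi$ vanishes identically only if $\xi=0$ and $c=0$. Homogeneity and compactness therefore give $\norm{Q_\xi}\gg|\xi|^m+|c|$.

Suppose that (i) holds, or that $|\xi|\ge T^{1-1/8m}$. Then $(T+|\xi|)^m\ll T^{1/8}\norm{Q_\xi}$, so
\[
|Q_\xi(g)|\ll e^{CR}T^{-1/8}\norm{Q_\xi},\qquad g\in E_\xi .
\]
Cover $B_R$ by $O(e^{AR})$ translates $g_0B_1$. Translation by $g_0$ changes the norm of a polynomial by a factor of at most $e^{CR}$. Theorem \ref{thm:nonconc}, applied to $\phi^{\chi'}_\xi$ at the points $xg_0$, gives
\[
\int_{E_\xi}|\phi^{\chi'}_\xi(xg)|^2dg\ll e^{CR}T^{-\delta_0/8}\|\phi_\xi^{\chi'}\|^2,
\]
where $\delta_0$ is the exponent in that theorem. Integration over these $\xi$ gives a contribution allowed by \eqref{eq:goal2}.

There remain the $|\xi|\le T^{1-1/8m}$ in case (ii). Put $\phi_i=-X_i(\Delta')^{-1}\phi$. Then $\phi=\sum X_i\phi_i$ and $\sum\norm{\phi_i}^2\le T^{-2}$. For small $Y$ we have
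\[
\pi(\exp Y)X_i\phi_i=\sum_lb_{il}(Y)\,\partial_l\big(\pi(\exp Y)\phi_i\big)
\]
with fixed smooth functions $b_{il}$. This applies on the support of $\chi'(\cdot/s)$, as $se^{CR}$ is small. One integration by parts and \eqref{eq:planch} yield
\[
\int_{|\xi|\le T^{1-1/8m}}\|\phi_\xi^{\chi'}\|^2d\xi\ll\big(T^{1-1/8m}+s^{-1}\big)^2T^{-2}\norm{\chi'}^2_{H^1}\ll T^{-1/4m}\norm{\chi'}_{H^1}^2 .
\]
Together with \eqref{eq:tails}, this completes the proof of \eqref{eq:goal2}.
\end{proof}

To verify \eqref{eq:NC} we use the following observation. Let $\g_{\rm nc}$ be the sum of the non-compact simple ideals of $\g$, identified with its dual by the Killing form. \emph{Every non-zero orbit in $\g_{\rm nc}$ is unbounded.} Indeed, $\mathrm{ad}\,X$ is diagonalizable over $\R$ for $X\in\p$. So an element with bounded orbit commutes with $\p$, and $\p$ generates $\g_{\rm nc}$.

\subsection{Equivariant subconvex bounds}

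\begin{thm}\label{thm:equiv}
Let $G$ be non-compact, and let $P$ commute with $K$. There is a $\delta>0$ such that, for all $\sigma\in\widehat K$, every Hecke--Maass form $\phi\in L^2_\sigma(M)$ satisfies
\[
\norm\phi_\infty\ll d(\phi)^{1/2}\lambda^{\frac{n-1}{2m}-\delta}.
\]
If $\phi$ has full rank, then
\[
\norm\phi_\infty\ll d(\phi)^{1/2}\lambda^{\frac{n-r}{2m}-\delta}.
\]
Here $d(\phi)\le d_\sigma^2$, and the implied constants are independent of $\sigma$.
\end{thm}

\begin{proof}
A cyclic $\sigma$-isotypic module has dimension at most $d_\sigma^2$, which gives the bound for $d(\phi)$.

Take $\g'=\g_{\rm nc}$ and $D=-\sum Y_i^2$, where the $Y_i$ form an orthonormal basis of $\kk\cap\g'$. This operator is a scalar on $L^2_\sigma(M)$. Its symbol is $\frac12|\xi|^2$ minus half the Killing form of $\xi$. It is unbounded on every non-zero orbit, so \eqref{eq:NC} holds.

The operator $2D-\Delta'$ is the Casimir operator of $\g'$, which is central. Hence $\Delta'$ commutes with $P$ on $L_\sigma^2(M)$. It also commutes with $K$, $\mathcal Z$ and the Hecke operators. For $T\ge1$ write $\phi=\phi^\flat+\phi^\sharp$, where the spectra of $\phi^\flat$ and $\phi^\sharp$ for $\Delta'$ lie in $[0,T^2)$ and $[T^2,\infty)$. Both parts have norm at most one and satisfy the same eigenvalue equations as $\phi$. Also $d(\phi^\flat),d(\phi^\sharp)\le d(\phi)$.

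Put $a=n-1$ in general, and $a=n-r$ for forms of full rank. Note that $a\ge1$. Theorem \ref{thm:general}(ii) and Corollary \ref{cor:convex}(2) give
\[
\|\phi^\sharp\|_\infty\ll T^{-\delta}d(\phi)^{1/2}\lambda^{a/2m}.
\]

To bound $\phi^\flat$, let $(f_i)$ be an orthonormal basis of the span of its $K$-translates. The function $\sum|f_i|^2$ is right $K$-invariant and dominates $|\phi^\flat|^2$. Let $B'$ be a compact neighborhood of $e$ in the connected subgroup $G'$ with Lie algebra $\g'$. Let $u$ run through a basis of the elements of order at most $\dim\g'$ in the enveloping algebra of $\g'$. Sobolev's inequality on $G'$, averaged over $K$, gives
\[
|\phi^\flat(x)|^2\ll\sum_{i,u}\int_K\int_{B'}|(uf_i)(xkg)|^2\,dg\,dk\ll\sum_{i,u}\norm{uf_i}^2\ll d(\phi)\,T^{C}.
\]
The second inequality holds because $K\times G'\to G$ is a submersion. The third is Nelson's estimate $\norm{uf}\ll\|(1+\Delta')^lf\|$ for $u$ of order at most $2l$ \cite[Section 6]{Ne}. Taking $T$ to be a small power of $\lambda$ proves the theorem.
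\end{proof}

\subsection{Non-equivariant subconvex bounds}

\begin{thm}\label{thm:nonequiv}
Suppose that $G$ has no compact factors. There is a $\delta>0$ such that every Hecke--Maass form satisfies
\[
\norm\phi_\infty\ll\lambda^{-\delta}\B(\phi)\ll\lambda^{\frac{\dim G-1}{2m}-\delta}.
\]
If $\phi$ has full rank, then $\norm\phi_\infty\ll\lambda^{\frac{\dim G-\rk H-1}{2m}-\delta}$.
\end{thm}

\begin{proof}
The symbol of $P$ has size $|\xi|^m$, so it is unbounded on every non-zero orbit. Apply Theorem \ref{thm:general}(i) with $\g'=\g$, $D=P$ and $T=\lambda^{1/m}$, and then Corollary \ref{cor:convex}(1).
\end{proof}

For these groups, this removes the convexity and class number assumptions from \cite[Theorem 7.9]{RW}. For forms of full rank, it goes beyond the exponent $\frac{\dim G-r}{2m}-\delta$ predicted in \cite{RW}.

\subsection{Automorphic forms and the scope of the results}
Let $\Delta$ be the Laplace operator of $G$. A vector of $K$-type $\sigma$ in an irreducible automorphic representation is an eigenfunction of $\mathcal Z$ and of $\Delta$. So Theorem \ref{thm:equiv} with $P=\Delta$ applies to all such vectors. If $\phi_1,\dots,\phi_{d_\sigma}$ is an orthonormal basis of one copy of $\sigma$, with Laplace eigenvalue $\lambda\geq1$, then
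\[
\sum_i|\phi_i(x)|^2=\sup_\phi|\phi(x)|^2\ll d_\sigma\,\lambda^{\frac{n-r}2-2\delta},
\]
the supremum being over the unit vectors in that copy. Thus \eqref{eq:sarnak} improves by a power for normalized Hecke eigensections of full rank of all automorphic vector bundles, uniformly in the bundle.

\begin{ex}[Holomorphic forms]
Let $G$ be connected, of Hermitian type and without compact factors. Let $\phi\in L^2_\sigma(M)$ be a Hecke--Maass form for $\Delta$ which is annihilated by $\p^-$. The graded module in the proof of Corollary \ref{cor:convex} is then a quotient of $S(\p^+)\otimes W$. Hence Proposition \ref{prop:convex} and Theorem \ref{thm:nonequiv} give $\norm\phi_\infty\ll d(\phi)^{1/2}\lambda^{n/8-\delta}$. In parallel scalar weight $l$ this reads $\norm\phi_\infty\ll l^{n/4-\delta}$.
\end{ex}

\begin{ex}[Weight vectors]
Let $G$ be arbitrary, possibly compact, and let $Y\in\g$ generate $\g$ as an ideal. The vectors $[X,\Ad(g)Y]$, with $X\in\g$ and $g\in G$, span $\g$. So $D=Y$ satisfies \eqref{eq:NC}. By Theorem \ref{thm:general}(ii), every Hecke--Maass form for $\Delta$ which is an eigenfunction of $Y$ satisfies $\norm\phi_\infty\ll\lambda^{-\delta}\B(\phi)$, uniformly in the weight.
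\end{ex}

\begin{rem}\label{rem:sharp}
Condition \eqref{eq:NC} cannot be dropped from Theorem \ref{thm:general}, and the first inequality of Theorem \ref{thm:nonequiv} fails for compact $G$. Let $G$ be compact and $P=\Delta$. Let $W\subset L^2(M)$ be an irreducible $G$-module of Hecke eigenfunctions, with arbitrarily large eigenvalue. For every non-zero $\phi\in W$ we have $\dim\V(\phi)\le\dim W$, so $\B(\phi)^2\ll\dim W$ by \eqref{eq:kernel}. On the other hand, the squares of an orthonormal basis of $W$ have total integral $\dim W$. Hence some unit vector $\phi\in W$ has $\norm\phi_\infty^2\gg\dim W\gg\B(\phi)^2$.
\end{rem}

\begin{thebibliography}{BHMM2}
\bibitem[AT]{AT} E. Assing and R. Toma, \emph{The orbit method in number theory through the sup-norm problem for $\mathrm{GL}(2)$}, arXiv:2503.06224.
\bibitem[BHMM1]{BHMM1} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{Beyond the spherical sup-norm problem}, arXiv:2107.05973.
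\bibitem[BHMM2]{BHMM2} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $\mathrm{GL}(n)$ and generalized spherical functions}, arXiv:2609.19121.
\bibitem[BM]{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of automorphic forms on $\mathrm{PGL}(n)$}, arXiv:1405.6691.
\bibitem[BP]{BP} V. Blomer and A. Pohl, \emph{The sup-norm problem for the Siegel modular space of rank two}, arXiv:1402.4635.
\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).
\bibitem[Ci]{Ci} D. Ciubotaru, \emph{Unitary representations attached to parabolic subgroups: the case of abelian unipotent radical}, arXiv:2510.11862.
\bibitem[Co]{Co} B. Conrad, \emph{Reductive group schemes}, Panor. Synth\`eses 42--43, Soc. Math. France, 2014.
\bibitem[dFS]{dFS} A. de Faveri and Z. Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.
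\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).
\bibitem[Gr]{Gr} B. H. Gross, \emph{On the Satake isomorphism}, in: Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.
\bibitem[H1]{Ho63} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.
\bibitem[H2]{Ho68} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).
\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem[JLLM]{JLLM} D. Jiang, B. Liu, C.-H. Lo and L. Mason-Brown, \emph{The FPP conjecture for $p$-adic groups}, arXiv:2509.18320.
\bibitem[KS]{KS} I. Khayutin and R. S. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.
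\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem[KR]{KR} B. Kostant and S. Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. 93 (1971).
\bibitem[Li]{Li} P. Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997).
\bibitem[Lin]{Lin} F.-H. Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991).
\bibitem[Lus]{Lu} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Lut]{Lut} C. Lutsko, \emph{Improved sup-norm bounds for locally symmetric spaces}, arXiv:2608.21580.
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.
\bibitem[Mar]{Ma} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.
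\bibitem[Ne]{Ne} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959).
\bibitem[NV]{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[RW]{RW} P. Ramacher and S. Wakatsuki, \emph{Subconvex bounds for Hecke--Maass forms on compact arithmetic quotients of semisimple Lie groups}, arXiv:1703.06973.
\bibitem[Sa]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.
\bibitem[SS1]{SS1} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.
\bibitem[SS2]{SS2} Z. Shem-Tov and L. Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.
\bibitem[SV]{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.
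\end{thebibliography}

\end{document}
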